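\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\WW}{\mathcal W}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}

\begin{document}

\title[Regular or stochastic: the exceptional set]{Real quadratic maps are regular or Collet--Eckmann outside a set of dimension less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that outside a set of parameters of Hausdorff dimension less than one, the map $x\mapsto x^2+c$ either has an attracting cycle or satisfies the Collet--Eckmann condition (and hence is stochastic). Among the at most finitely renormalizable parameters, the exceptional set has dimension exactly $1/2$. We also show that the lengths of the maximal renormalization windows are summable to any power greater than $1/2$.
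\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out how small the exceptional set in the Regular or Stochastic Theorem is.

Let $P_c:x\mapsto x^2+c$, $c\in[-2,1/4]$. The map $P_c$ is \emph{regular} if it has an attracting cycle, and \emph{stochastic} if it has an absolutely continuous invariant probability measure. It is \emph{Collet--Eckmann} if $|DP_c^n(c)|$ grows exponentially. Collet--Eckmann maps are stochastic (see \cite{NS}).

Stochastic parameters have positive measure \cite{J,BC}. Lyubich \cite{L3}, building on \cite{L1,L2} and on the work of Martens and Nowicki \cite{MN}, proved that almost every parameter is regular or stochastic. Avila and Moreira \cite{AM1} replaced ``stochastic'' by ``Collet--Eckmann'', and showed that this survives quasi-symmetric changes of parameter \cite{AM3}. There are extensions to analytic families and to higher degree \cite{ALM,AM2,ALS,Cl}. All of these are statements about Lebesgue measure.

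Less is known about Hausdorff dimension. Let $\II$ be the set of infinitely renormalizable parameters. Lyubich \cite{L4} showed that $\HD(\II)\ge1/2$. An unpublished manuscript of Avila and Moreira \cite{AM4}, which I know only at second hand, is reported to show that $\II$, and the set of parameters that are neither regular nor stochastic, have dimension less than one. These two statements are reproved below, and no priority is claimed for them. I know of no earlier dimension bound for the larger set
$$\EE=\{c\in[-2,1/4]:\ P_c \text{ is neither regular nor Collet--Eckmann}\},$$
and of no earlier sharp bound.

\begin{thm}[Regular or Collet--Eckmann]\label{main}
$\HD(\EE)=\HD(\II)<1$.
\end{thm}

The parameters that are neither regular nor stochastic form a set between $\II$ and $\EE$, so that set has the same dimension. Away from $\II$ the dimension can be computed:

\begin{thm}[Finitely renormalizable parameters]\label{half}
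$\HD(\EE\sm\II)=1/2$.
\end{thm}

Let us call a homeomorphism of $\R$ \emph{$K$-qs} if it extends to a $K$-quasiconformal map of $\C$. Let $\WW$ be the family of maximal renormalization windows.

\begin{thm}[Sizes of the windows]\label{windows}
If $s>1/2$ then $\sum_{W\in\WW}|W|^s<\infty$. More generally, if $h$ is $K$-qs, $|h[-2,0]|=1$ and $s>1-1/(2K^2)$, then $\sum_{W\in\WW}|hW|^s\le C(K,s)$.
\end{thm}

\begin{thm}[Quasi-symmetric robustness]\label{qs}
For every $K$ there is $s(K)<1$ such that $\HD(h\EE)\le s(K)$ for all $K$-qs maps $h$.
\end{thm}

Let us describe the ingredients. We treat superattracting parameters as one treats rational numbers in Diophantine approximation, with the period in the role of the denominator. As we zoom in on a parameter $c$, there are ranges of scales in which $c$ stays next to the superattracting parameter of least period in view, or next to an endpoint of a large window. We call such ranges \emph{descents}. A descent carries no information about $c$. So the parameters that spend half of their scales in descents form a set of dimension at most $1/2$. This count is of Jarn\'{\i}k--Besicovitch type, and is close to the one for mean porous sets \cite{KR}.

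The heart of the paper is a deterministic statement: a finitely renormalizable map with only repelling cycles, which spends less than half of its scales in descents, is Collet--Eckmann. In \S\ref{descents} we use the parapuzzle of \cite{L2} to show that a close approach to a window forces the proportion of descents up to $1/2$. The estimate passes through central cascades of any length. It also gives Theorem \ref{windows}, which controls $\II$ by means of the uniform quasi-symmetry proved in \cite{L3}. In \S\ref{CE} we obtain summability, by a variant of the criterion of \cite{MN}, and then exponential growth. The last step uses the bound periods of Benedicks and Carleson \cite{BC}, and sums over deep returns in the spirit of Tsujii \cite{T} and Gao and Shen \cite{GS}.

Let us finish with what is not proved here. We do not find the value of $\HD(\II)$. The exponent $1/2$ is sharp for the Collet--Eckmann condition, but for stochasticity alone it is only an upper bound. Nothing is claimed for maps with several critical points, for which even the almost everywhere statement appears to be open (see \cite{Sm} for a partial result).

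\smallskip{\bf Notations.} We write $f=P_c$. The letter $C$ denotes large constants and $\kappa$ small positive ones; they may change from line to line. The relation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

An inverse branch of an iterate of $f$ on a real interval extends univalently to the disk having that interval as a diameter, so the Koebe Theorem applies to it. We also use Ma\~n\'e's Theorem \cite{MS}: if all cycles are repelling, then the derivative grows uniformly exponentially along orbit segments that avoid a fixed neighborhood of $0$.

\section{Puzzle and parapuzzle}\label{puzzle}

\subsection{Windows and tubes}
A parameter is a \emph{center} of period $p$ if $0$ has exact period $p$. Let $\WW_j$ be the family of windows of the $(j+1)$-fold renormalization, so that $\WW_0=\WW$. The windows in one family have disjoint interiors. Let $[c_*,-3/4]$ be the doubling window.

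A \emph{tube} over a parameter disk $\Delta$ is a family of topological disks whose boundaries move holomorphically. A holomorphic function on $\Delta$ with values in a tube has \emph{degree} $d$ if it is proper with winding number $d$. A function of degree one is a \emph{diagonal}. By the Argument Principle, a diagonal meets each interior leaf of the motion exactly once, and it is again a diagonal to any subtube, over the disk where it takes values in that subtube \cite[\S2]{L2}.

\subsection{The principal nest}\label{nest}
Let $c\in[-2,c_*)$. The following objects are constructed in \cite[\S3]{L2}, for as long as the critical orbit keeps returning. As in \cite[\S3]{AM2}, every return, central or not, gives a new level. All the disks are symmetric about $\R$.

There is a nest of puzzle pieces $V_0\supset V_1\supset\dots\ni0$ with real traces $I_n=(-a_n,a_n)$. The first return map to $V_n$ has a central branch $g_n=f^{p_n}:V_{n+1}\to V_n$ of degree two. Its other branches are univalent. For a finite word $u$ in the non-central branches, let $V_n^u$ be the domain mapped onto $V_n$ along $u$. The \emph{landing domain} $C_n^u\subset V_n^u$ is the part mapped onto $V_{n+1}$. Put
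$$\xi_n=g_n(0),\qquad D_n=|Df^{p_n-1}(c)|,\qquad G_n=D_n|\xi_n|,\qquad \lambda_n=a_{n+1}/a_n .$$

There is a nest of parapuzzle pieces $\Delta_0\supset\Delta_1\supset\dots\ni c$. Over $\Delta_n$, the boundaries of all the $V_n^u$ and $C_n^u$ belong to one holomorphic motion of $\C$, and $\xi_n$ is a diagonal to $V_n$. Let $u$ be the word for which $\xi_n\in C_n^u$ at $c$. Then $\Delta_{n+1}=\{\xi_n\in C_n^u\}$, and we put $\Delta_n^u=\{\xi_n\in V_n^u\}$.

Level $n$ is \emph{central} if $u$ is empty; in that case $g_{n+1}$ is a restriction of $g_n$. A \emph{top} level is level $0$ or a level that follows a non-central one. For a top level $k$, the maps $g_k$ form a full unfolded quadratic-like family over $\Delta_k$. The real trace of its Mandelbrot set is a window $W_k\in\WW$, and every maximal window of period greater than two arises in this way. Let $\hat c_k$ be its center, and let $\delta_k=|c-\hat c_k|$.

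\subsection{The initial level}\label{initial}
The whole interval $[-2,c_*)$ lies in a single Misiurewicz wake $\Delta_{-1}$, with root $c_*$. Let $Y\ni0$ and $Z$ be the puzzle pieces of depth one attached to the point $-\alpha$, where $\alpha$ is the dividing fixed point. Then $g_{-1}=f^2:V_0\to Z$ has degree two, and $\xi_{-1}=f^2(0)$ is a diagonal to $Z$ over $\Delta_{-1}$. The domains $X\subset Z$ of first landing in $V_0$ move holomorphically over $\Delta_{-1}$, and $\Delta_0$ is the disk where $\xi_{-1}$ lies in one of them \cite[\S3]{L2}. We regard $-1$ as a non-central top level, with window $W_{-1}=[c_*,-3/4]$ and with $Z$ in the role of $V_{-1}$. We have
\begin{equation}\label{init}
\md(Z\sm X)\gtrsim1,\quad \md(\Delta_{-1}\sm\Delta_0)\gtrsim1,\quad \dist(c,\partial\Delta_{-1})\gtrsim\dist(\xi_{-1},\partial Z),\quad a_0^2\asymp|c-c_*|.
\end{equation}
Indeed, the puzzle of depth two moves holomorphically over a neighborhood of $\bar\Delta_{-1}$. This gives the third bound. Lifting this motion by $f^2$, we see that the annulus $Y\sm\bar V_0$ moves over $\Delta_{-1}$ with bounded dilatation. Every landing branch extends univalently onto $Y$, with domain in $Z$. So $X$ has a collar in $Z$ which is a conformal copy of that annulus. This gives the first bound and, by holonomy, the second. The last one is a direct calculation from $f^2(a_0)=-\alpha$.

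\subsection{Geometric bounds}
We rely on the following two results of Lyubich.

\begin{thm}[{\cite[Theorems I--III]{L1}, \cite[Theorem A]{L2}}]\label{moduli}
There is $B>0$, independent of $c\in[-2,c_*)$, such that for the $l$-th top level $k\ge0$,
$$\md(V_k\sm V_{k+1})\ge Bl,\qquad \md(\Delta_k\sm\Delta_{k+1})\ge Bl .$$
\end{thm}

\begin{thm}[{\cite[Lemmas 2.4, 2.5, 2.7 and Theorem 2.17]{L3}}]\label{compact}
For a top level $k\ge0$, conjugate $g_k$ linearly to the form $\gamma+z^2+\dots$, and rescale the parameter so that $\hat c_k=0$ and $|W_k|=1$. The families so obtained are pre-compact in the Carath\'eodory topology. Every limit is a full unfolded quadratic-like family or the quadratic family, and it is transversal to the hybrid classes.
\end{thm}

In particular $\lambda_k\lesssim e^{-\kappa l}$ on the $l$-th top level. Let $k$ be a central top level. By the Koebe Theorem,
\begin{equation}\label{koebe}
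|g_k(x)-\xi_k|\asymp D_kx^2,\qquad x\in\bar I_{k+2}.
\end{equation}
Since $|\gamma|=G_k$, compactness shows that $G_k\lesssim1$ if $c\in W_k$, that $G_k\gtrsim1$ if $c\notin W_k$, and that $\delta_k\lesssim|W_k|$ if $G_k\lesssim1$.

If $c$ is exactly $j$ times renormalizable, with recurrent non-periodic critical point and no non-repelling cycles, the same theory applies to the last renormalization \cite{L2,AM2}. There are then infinitely many top levels, the windows $W_k$ belong to $\WW_j$, and the constants may depend on $c$.

\section{Descents}\label{descents}

\subsection{Counting}
Fix one of the families $\WW_j$. An interval of scales $(b,a)\subset(0,1)$ is a \emph{descent} for $c$ if one of the following holds:
\begin{itemize}
\item there is a center $\hat c$, of some period $p$, with $|c-\hat c|\le b$, and it is the only center of period at most $p$ in $(c-a,c+a)$;
\item there is a window $W\in\WW_j$ with $|W|\ge a$ having an endpoint within distance $b$ of $c$.
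\end{itemize}
Its \emph{depth} is $\log(a/b)$. Given a \emph{penalty} $C_0$, let
$$P(c,r)=\sup\sum_i\bigl(\log(a_i/b_i)-C_0\bigr),$$
where the supremum is over finite families of disjoint descents $(b_i,a_i)\subset(r,1)$.

\begin{lem}\label{count}
Let $K\ge1$, $0<\theta<1$ and $s>1-\theta/K^2$. There is a penalty $C_0$ with the following property. Let $h$ be $K$-qs with $|h[-2,0]|=1$, and let $C_1>0$, $0<\rho<1$. Consider the $c\in[-2,1/4]$ for which some $r<1$ satisfies
$$\rho/2<|h[c-r,c+r]|\le\rho,\qquad P(c,r)\ge\theta\log(1/r)-C_1 .$$
Their $h$-images can be covered by $C\rho^{-s}$ intervals of length $\rho$, where $C=C(K,\theta,s,C_1)$.
\end{lem}

\begin{proof}
Fix a large integer $N$. For an $N$-adic interval $Q$, let $3Q$ be the concentric interval three times as long. Attach to $Q$ the following points:
\begin{itemize}
\item the image of the center of least period among those with image in $3Q$, if that center is unique;
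\item the endpoints of those intervals $hW$, $W\in\WW_j$, which meet $3Q$ and have length at least $|Q|$.
\end{itemize}
There are at most $11$ such points. Call a child $Q'$ of $Q$ \emph{marked} if it lies within distance $|Q'|$ of one of them. At most $44$ children of $Q$ are marked.

Put $\psi(r)=|h[c-r,c+r]|$. By quasi-symmetry, $\psi(a)/\psi(b)\gtrsim(a/b)^{1/K}$ for $b<a$, and $\psi(r)\gtrsim r^K$. Let $(b,a)$ be a descent. If $h(c)\in Q'\subset Q$, $\psi(b)\le|Q'|$ and $|Q|\le\kappa\psi(a)$, then $Q'$ is marked. So the descent produces at least $(K^{-1}\log(a/b)-C)/\log N-3$ marked intervals containing $h(c)$. Disjoint descents produce different ones.

Let $N^{-m-1}<\rho\le N^{-m}$. If $C_0$ is large in terms of $N$ and $K$, then the interval of generation $m$ containing $h(c)$ has at least $\theta m/K^2-C$ marked ancestors. The number of such intervals is at most $C\,2^m44^mN^{(1-\theta/K^2)m}$. For large $N$ this is $O(N^{sm})$.
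\end{proof}

Let us call $c$ \emph{shallow} (with respect to $\WW_j$) if there are $\theta<1/2$, a penalty $C_0$ and a constant $C$ such that
\begin{equation}\label{shallow}
P(c,r)\le\theta\log(1/r)+C\qquad\text{for all } r<1 .
\end{equation}
A parameter that is not shallow satisfies the hypothesis of Lemma \ref{count}, for any $\theta<1/2$, with arbitrarily small dyadic $\rho$. Hence
\begin{equation}\label{deep}
\HD\bigl(h\{c:\ c\text{ is not shallow}\}\bigr)\le1-1/(2K^2).
\end{equation}

\subsection{Descents to the centers}
For a top level $k\ge0$ put $\ell_k=\log(a_{k-1}/|\xi_k|)$, with the convention $a_{-1}=a_0$.

\begin{lem}\label{center}
There is an interval $J_k$ containing $c$ and $\hat c_k$ with the following properties. It is disjoint from the windows of the earlier top levels, and $\hat c_k$ is its only center of period at most $p_k$. If $\ell_k\ge C$, then
$$\delta_k\le Ce^{-\ell_k}\dist(\hat c_k,\partial J_k).$$
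\end{lem}

\begin{proof}
Level $n=k-1$ is non-central. Let $u$ be its word and let $\Delta=\Delta_n^u$ (for $n=-1$, let $\Delta=\Delta_0$). Let $J_k$ be the real trace of $\Delta$. Over $\Delta$ the critical orbit follows $u$, so it does not hit $0$ before time $p_k$. At time $p_k$ it does so only at $\hat c_k$. This gives the combinatorial assertions.

Let $\phi$ be the inverse branch along $u$, so that $\phi(\xi_k)=\xi_n$. Let $y_0$ and $y_\pm$ be the holomorphic continuations, in the parameter, of $\phi(0)$ and $\phi(\pm a_n)$. Put
$$F_\pm=(\xi_n-y_0)/(y_\pm-y_0).$$
These functions vanish at $\hat c_k$ and equal $1$ at the respective endpoints of $J_k$. By the Koebe Theorem, $|F_\pm(c)|\lesssim e^{-\ell_k}$. By Lemma \ref{A1}, it is enough to find a disk $\Delta'$ with $\md(\Delta'\sm\Delta)\gtrsim1$ on which $F_\pm$ is holomorphic and takes each of the values $0$ and $1$ exactly once.

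The last two properties hold on $\Delta_n$, since $\xi_n$ is a diagonal. For $n=-1$ the modulus is bounded below by (\ref{init}). For $n\ge0$ we use the following remark.

\smallskip\noindent
(T) \emph{Let $m\ge-1$ be a top level, $\Delta^\circ\subset\Delta_{m+1}$ a disk, and $\zeta$ a function of degree at most two from $\Delta^\circ$ to the tube $V_m$. If $X$ is a landing domain of level $m$, then each component $\Omega$ of $\{\zeta\in X\}$ satisfies $\md(\Delta^\circ\sm\Omega)\gtrsim1$.}

\smallskip
Indeed, $\Delta_{m+1}$ has bounded hyperbolic diameter in $\Delta_m$. So the motion $h_{c'}$ of level $m$, based at $c$, has bounded dilatation over $\Delta^\circ$. Then $c'\mapsto h_{c'}^{-1}(\zeta(c'))$ is a proper quasiregular map $\Delta^\circ\to V_m$ of bounded dilatation and degree at most two. Also $\md(V_m\sm X)\gtrsim1$. This proves (T).

If a level $i$ is not a top level, let $m<i$ be the last top level before it. Then $g_m^{i-m}:V_i\sm V_{i+1}\to V_m\sm V_{m+1}$ is an unbranched covering. The components of the preimages of the non-central domains of level $m$ are the \emph{Bernoulli domains} of level $i$. They move holomorphically over $\Delta_i$, and each is mapped univalently onto $V_m$. An orbit starting in one of them does not return to $V_i$ before this map has been applied.

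\emph{Case 1: $n$ is not a top level.} Let $\Delta^\circ\subset\Delta_n$ be the disk where $\xi_n$ stays in its Bernoulli domain. Let $\zeta$ be the image of $\xi_n$ in $V_m$; it is a diagonal over $\Delta^\circ$. Since $V_n\subset V_{m+1}$, the orbit of $\zeta$ lands in $V_{m+1}$ no later than the word $u$ ends. So $\Delta$ lies in a component $\Omega$ as in (T), and $\md(\Delta^\circ\sm\Delta)\gtrsim1$. Take $\Delta'=\Delta_n$.

\emph{Case 2: $n$ and $m=n-1$ are top levels.} The function $\zeta=g_m(\xi_n)$ has degree two over $\Delta_n$. The map $g_m$ takes the domain of the first letter of $u$ onto a landing domain of level $m$. So (T) applies with $\Delta^\circ=\Delta'=\Delta_n$.

In the remaining cases $n$ is a top level and $n-1$ is not. Write $g=g_{n-1}$. Call a branch of level $n$ \emph{immediate} if it is a restriction of $g$.

\emph{Case 3: $u$ has a letter that is not immediate.} Let $v$ be the part of $u$ before the first such letter. Over $\Delta_n^v$, apply $v$ to $\xi_n$, and then apply $g$. The result is a function of degree two to the tube $V_{n-1}$. At $c$ its value lies in a Bernoulli domain of level $n-1$. Let $\Delta^\circ\ni c$ be the component of the set where it stays in that domain. Its image in $V_m$ has degree at most two over $\Delta^\circ$. We conclude as in Case 1, with $\Delta'=\Delta_n$.

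\emph{Case 4: all letters of $u$ are immediate.} Let $\Delta'$ be the disk $\Delta^\circ$ given by Case 1 for level $n-1$. Then $\md(\Delta'\sm\Delta_n)\gtrsim1$. Over $\Delta'$ the critical value $\xi_{n-1}$ of $g$ is a diagonal to a Bernoulli domain, so it stays outside $V_n$. Hence the immediate branches, and with them $y_0$ and $y_\pm$, continue over $\Delta'$. Pull these three points back along the word of level $n-1$; they then lie in the Bernoulli domain. Define $F_\pm$ using these pullbacks, with $\xi_{n-1}$ in place of $\xi_n$. The new functions have all the required properties, and the Koebe estimate is unchanged.
\end{proof}

\subsection{The speed of the critical value}
Put
$$\sigma_n=\dist(c,\partial\Delta_n),\qquad b_n=\dist(\xi_n,\partial V_n),\qquad \tau_n=\frac{b_n}{D_n\sigma_n}.$$
Thus $\tau_n$ compares the speed of $\xi_n$ in the parameter with the phase derivative $D_n$.

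\begin{lem}\label{speed}
We have $\tau_{-1}\lesssim1$ and $\tau_{n+1}\lesssim\tau_n$. If $k$ is a central top level, then
\begin{equation}\label{delta}
\delta_k\gtrsim|\xi_k|/(D_k\tau_k).
\end{equation}
\end{lem}

\begin{proof}
The first bound is part of (\ref{init}). Let $r_n=\dist(0,\partial V_n)$, and let $X\ni\xi_n$ be the landing domain. The maps $g_n:V_{n+1}\to V_n$ and $g_n:V_{n+2}\to X$ are double coverings branched at $0$. Comparing conformal radii, we get
$$b_n\asymp D_nr_{n+1}^2,\qquad \dist(\xi_n,\partial X)\asymp D_nr_{n+2}^2 .$$
Lemma \ref{A2}, applied to the leaves through $\partial X$, gives $\sigma_{n+1}\gtrsim\sigma_nr_{n+2}^2/r_{n+1}^2$. Since $\tau_n\asymp r_{n+1}^2/\sigma_n$, this is the second bound.

On a central top level, $|\xi_k|\lesssim b_k$ by Theorem \ref{moduli}. Lemma \ref{A2} with $w\equiv0$ then gives (\ref{delta}).
\end{proof}

A constant per level is too much to lose in a long cascade. The next lemma bounds the loss in terms of a descent to the window.

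\begin{lem}[Central cascades]\label{cascade}
Let $k$ be a central top level, and let $n$ be the first non-central level after it. Put $\eta_k=\dist(c,W_k)/\delta_k$. Then
$$\tau_n\le C(2+\ell_k)^C\,\eta_k^{-2}\,\tau_k .$$
\end{lem}

\begin{proof}
We drop the index $k$ from $g,\xi,D,G,W,\ell,\eta$. Call a number of steps \emph{short} if it is $O(\log(2+\ell))$. By Lemma \ref{speed}, a short run of levels costs an admissible factor.

Fix a large $K_0$. By (\ref{koebe}),
\begin{equation}\label{double}
D|g(x)|\ge(D|x|)^{3/2}\qquad\text{if } x\in\bar I_{k+2}\text{ and }D|x|\ge\max(K_0,G).
\end{equation}
Since $Da_k\le Ge^{\ell}$, such a point leaves $I_{k+2}$ in a short time. If $G\ge K_0$, this applies to $\xi$, and the whole cascade is short.

So assume $G\asymp1$. Applying (\ref{double}) to the endpoints of the $I_{k+i}$, we get
\begin{equation}\label{bottom}
Da_{k+i}\le K_0\qquad\text{for } C\log(2+\ell)\le i\le n-k .
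\end{equation}
Suppose $\dist(c,W)/|W|$ is bounded below. By Theorem \ref{compact}, in bounded time the critical orbit of $g$ leaves $I_{k+2}$ or reaches size $K_0/D$. Again the cascade is short.

We may therefore assume that $c$ is close to an endpoint of $W$, so that $\delta_k\asymp|W|$. We work in the normalization of Theorem \ref{compact}. Let $x_j=g^j(0)$ and $e_j=|Dg^{j-1}(x_1)|$. Let $\beta>0$ be the non-dividing fixed point of the map at that endpoint. Let $q$ be the last moment before the orbit passes $\beta+\kappa$, where $\kappa$ is small and fixed. The points $x_1,\dots,x_q$ stay a definite distance from $0$ and from the boundary of the domain. By compactness and (\ref{double}), $n-k-q$ is short. We claim that
\begin{equation}\label{sums}
\Bigl(\sum_{j\le q}e_j\Bigr)\Bigl(\sum_{j\le q}e_j^{-1}\Bigr)\lesssim\eta^{-2}.
\end{equation}

Near the parabolic endpoint the $x_j$ increase, and transversality gives $x_{j+1}-x_j\gtrsim\eta$. Thus $q\lesssim1/\eta$. The intervals $[x_j,x_{j+1}]$ have disjoint interiors, so bounded distortion gives $e_j\asymp x_{j+1}-x_j$. The two sums are therefore $O(1)$ and $O(\eta^{-2})$.

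Near the other endpoint, transversality puts $x_2$ at distance $\asymp\eta$ beyond the repelling fixed point. So the $e_j$ grow geometrically up to $O(1/\eta)$, and the two sums are $O(1/\eta)$ and $O(1)$. This proves (\ref{sums}).

Now change the normalized parameter by a complex number $t$. The displacements $d_j$ of the points $x_j$ satisfy $d_1\le C|t|$ and
$$d_{j+1}\le|g'(x_j)|\,d_j(1+Cd_j)+C|t|.$$
If $|t|/\eta^2$ is small enough, induction and (\ref{sums}) give $d_j\le C|t|e_j\sum_{i\le j}e_i^{-1}$ for $j\le q$, and $\sum d_j$ is small. So the critical orbit stays in $V_{k+1}$ up to time $q$. Hence $\sigma_{k+q}\gtrsim\eta^2|W|$.

If $q$ is short, so is the cascade. Otherwise $b_{k+q}\lesssim1/D$ by (\ref{bottom}), while $|W|\asymp\delta_k\gtrsim1/(D^2\tau_k)$ by (\ref{delta}). Therefore $\tau_{k+q}\lesssim\eta^{-2}\tau_k$. The remaining levels form a short run.
\end{proof}

\subsection{The main estimate}

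\begin{prop}\label{key}
There is $\kappa>0$ with the following property. Given $\eps>0$ and a penalty $C_0$, there is $C$ such that on any central top level $k$ with $\xi_k\ne0$, the quantity $P=P(c,\kappa\delta_k)$ satisfies
$$\log\frac1{|\xi_k|}\le(1+\eps)P+C,\qquad \log\frac1{\delta_k}\le(2+\eps)P+\log G_k+C .$$
For $c\in[-2,c_*)$ and the family $\WW_0$, the constants do not depend on $c$. If $c$ is exactly $j$ times renormalizable, the same holds for $\WW_j$, with constants depending on $c$.
\end{prop}

\begin{proof}
Let $i$ run over the top levels from $0$ to $k$, and let $l$ be their number. We use the following descents, omitting those whose depth is bounded:
\begin{itemize}
\item $(|c-c_*|,1/2)$, to the doubling window;
\item $(\delta_i,A_i)$, where $A_i=\frac12\dist(\hat c_i,\partial J_i)$; its depth is at least $\ell_i-C$ by Lemma \ref{center};
\item $(\dist(c,W_i),\kappa\delta_i)$, for central $i<k$; its depth is $\log(1/\eta_i)-C$.
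\end{itemize}
In the last case $|W_i|\ge\delta_i-\dist(c,W_i)$, so this is indeed a descent.

Let $-1\le i'<i$ be top levels. Both $J_i$ and $\Delta_i$ miss $W_{i'}$. Hence $A_i\le\dist(c,W_{i'})$ whenever the second descent is used. If $i$ is central, then $c$ and $\hat c_i$ lie in $\Delta_{i+1}$, so $\kappa\delta_i\le\sigma_i\le\dist(c,W_{i'})$ by Theorem \ref{moduli}. Thus the descents are disjoint and lie above the scale $\kappa\delta_k$. So
$$P\ge\Sigma-Cl,\qquad\text{where}\quad\Sigma=\log\frac1{|c-c_*|}+\sum_i\ell_i+\sum_{i<k\text{ central}}\log\frac1{\eta_i}.$$

If $i'$ is the top level preceding $i$, then $\xi_{i'}=\xi_{i-1}\in I_{i-1}$. So the sum of the $\ell_i$ telescopes to at least $\log(a_0/|\xi_k|)$. With (\ref{init}), this gives
$$\Lambda:=\log\frac1{|\xi_k|}\le\log\frac1{|c-c_*|}+\sum_i\ell_i+C\le\Sigma+C .$$
By Theorem \ref{moduli}, $l\lesssim1+\sqrt\Lambda$. So $Cl\le\eps\Sigma+C$, and the first inequality follows after decreasing $\eps$.

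By (\ref{delta}), $\log(1/\delta_k)\le2\Lambda+\log G_k+\log\tau_k+C$. By Lemmas \ref{speed} and \ref{cascade},
$$\log\tau_k\le2\sum\log(1/\eta_i)+C\sum\log(2+\ell_i)+Cl .$$
Since $C\log(2+\ell)\le\eps\ell+C$, we get $\log(1/\delta_k)\le(2+\eps)\Sigma+\log G_k+Cl$. This gives the second inequality.

In the $j$ times renormalizable case, start from a fixed deep top level and absorb the earlier levels into $C$.
\end{proof}

\section{The Collet--Eckmann condition}\label{CE}

\begin{thm}\label{shallowCE}
Let $c$ be exactly $j$ times renormalizable, with all cycles repelling. If $c$ is shallow with respect to $\WW_j$, then $P_c$ is Collet--Eckmann.
\end{thm}

The non-recurrent case follows from Ma\~n\'e's Theorem, so assume that $0$ is recurrent. In this section constants may depend on $c$. Fix $\theta<1/2$ and $C_0$ as in (\ref{shallow}), and put
$$x_n=f^n(c),\qquad E_n=Df^n(c),\qquad A_n=\sum_{i<n}|E_i|/|x_i| .$$

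\subsection{Summability}

\begin{lem}\label{scaling}
$\sum_n\lambda_n^\beta<\infty$ for every $\beta>0$.
\end{lem}

\begin{proof}
The sum over the top levels converges by Theorem \ref{moduli}. Let $k$ be a central top level. Choose $\eps$ with $(2+\eps)\theta<1$. Proposition \ref{key} and (\ref{shallow}) give
$$\log G_k\ge\kappa\log(1/\delta_k)-C\ge\kappa\log(1/|\xi_k|)-C .$$
So $G_k$ grows at least exponentially in the number of top levels.

Let $n>k$ be a level before the next top level. Then $\xi_k\in I_n$, and (\ref{koebe}) gives $D_ka_{n+1}^2\lesssim a_n$. Thus $\lambda_n\lesssim(D_ka_n)^{-1/2}\le G_k^{-1/2}$. For large $k$ the $a_n$ therefore decrease geometrically along the cascade, and the cascade contributes $O(G_k^{-\beta/2})$ to the sum.
\end{proof}

\begin{lem}\label{summable}
$\sum_n|E_n|^{-\beta}<\infty$ for every $\beta>0$. Moreover, the derivatives of the first landing maps to the intervals $I_n$ are bounded below, uniformly in $n$.
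\end{lem}

\begin{proof}
Let $n$ be large, let $R$ be the first return map to $I_n$, and let $d(x)=a_n-|x|$. For $x$ in the domain of $R$, write $R=F\circ f$ near $x$, where $F:X\to I_n$ is a first landing branch. Put $e(x)=|F'(fx)|$.

The branch $F$ extends to a diffeomorphism $\hat X\to I_{n-1}$, because a pullback of $I_{n-1}$ that contains $0$ lies in $I_n$. So $F$ has bounded distortion, and both components of $\hat X\sm X$ have length $\gtrsim|X|/\lambda_{n-1}$. The orbit of $f(a_n)$ never enters $I_{n-1}$, so $f(a_n)\notin\hat X$. Hence $|X|\lesssim\lambda_{n-1}a_nd(x)$.

Furthermore, one component of $X\sm\{fx\}$ has length at most $\max(|x|,a_{n+1})^2$. It is the left one if the branch is non-central, and the right one if it is central. We obtain
\begin{equation}\label{e}
e(x)\gtrsim\frac1{\lambda_{n-1}d(x)},\qquad e(x)\gtrsim\frac{d(Rx)}{\max(|x|,a_{n+1})^2}.
\end{equation}
Taking the geometric mean,
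\begin{equation}\label{cheb}
2\max(|x|,a_{n+1})\,e(x)\ge\Lambda\sqrt{d(Rx)/d(x)},\qquad\Lambda=\kappa\lambda_{n-1}^{-1/2}.
\end{equation}
For $x\notin I_{n+1}$ the left-hand side is $|R'(x)|$. So the first landing from $I_n$ to $I_{n+1}$ has derivative at least $1$. The second assertion follows by induction, starting from Ma\~n\'e's Theorem.

Let $S_n$ be the supremum of $\sum_{i<r}|Df^i(fx)|^{-\beta}$ over $x$ in the domain of $R$, where $r$ is the return time of $x$. It is finite by Ma\~n\'e's Theorem. Let $y_0\in I_{n+1}$ and $y_i=R^iy_0$, and suppose that $y_1,\dots,y_i\notin I_{n+1}$. Let $\Gamma_i$ be the modulus of the derivative along the orbit from $f(y_0)$ to $f(y_i)$. Then $\Gamma_0=1$ and $\Gamma_i=2|y_i|e(y_{i-1})\Gamma_{i-1}$.

If $|y_i|\le a_n/2$, multiplying the inequalities (\ref{cheb}) gives $\Gamma_i\ge\Lambda^i/\sqrt2$. Otherwise (\ref{e}) gives $\Gamma_i\gtrsim\Gamma_{i-1}/\lambda_{n-1}$. By induction, $\Gamma_i\ge(\Lambda/2)^i$. Hence
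$$S_{n+1}\le S_n\bigl(1+C\lambda_{n-1}^{\beta/2}\bigr).$$
By Lemma \ref{scaling} the $S_n$ are bounded. Taking $x=0$ gives the first assertion.
\end{proof}

\subsection{Deep returns are descents}
By the transversality theorem of Levin \cite{Le} and Avila \cite{A}, absolute convergence of the series $T=\sum_{n\ge0}E_n^{-1}$ implies that $T\ne0$.

Fix a small $\vartheta\in(0,1/32)$. Suppose that we move either the initial point $c$ or the parameter $c$ by $t$, where $|t|\le\vartheta/A_n$. Since $\sum|E_i|^{-1}<\infty$, induction on $i\le n$ shows that $x_i$ moves by $O(|tE_i|)$. So the relative displacements of $x_0,\dots,x_{n-1}$ have sum $O(\vartheta)$. Therefore
\begin{equation}\label{shadow}
x_i\ (i<n)\ \text{ and }\ E_i\ (i\le n)\ \text{ change by factors } 1+O(\vartheta)\in[1/2,2].
\end{equation}

In particular, there are no centers of period at most $n$ within distance $\vartheta/A_n$ of $c$. On this interval, for large $n$, the derivative $dx_n/dc=E_n\sum_{i\le n}E_i^{-1}$ has constant sign and is comparable to $E_nT$. If $A_{n+1}/A_n$ is large, the interval thus contains exactly one center of period $n+1$, at distance $O(|x_n/E_n|)=O(1/A_{n+1})$ from $c$. So $(C/A_{n+1},\vartheta/A_n)$ is a descent. These descents are disjoint, and (\ref{shallow}) yields a constant $C_1$ such that for all $m$,
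\begin{equation}\label{jumps}
\sum_{1\le n\le m}\Bigl(\log\frac{A_{n+1}}{A_n}-C_1\Bigr)^+\le\theta\log A_{m+1}+C .
\end{equation}

\subsection{Proof of Theorem \ref{shallowCE}}
Put $\beta=(1-2\theta)/20$; we may assume $\theta>0$.

\emph{Bound periods.} For small $x\ne0$, let $p$ be the largest integer with $x^2A_p\le\vartheta$. Then
$$\vartheta/x^2<A_{p+1}=\sum_{i\le p}2E_i^2/|E_{i+1}| .$$
Since $\sum|E_i|^{-\beta}<\infty$, there is $q=q(x)\le p$ with $x^2E_q^2\gtrsim|E_{q+1}|^{1-\beta}$. Put $\mu(x)=\log|Df^{q+1}(x)|$. By (\ref{shadow}), and since $|E_q|\le8A_q$,
\begin{equation}\label{mu}
\tfrac12(1-\beta)\log|E_{q+1}|-C\le\mu(x)\le\log(1/|x|).
\end{equation}
As $x\to0$, both $q$ and $\mu$ tend to infinity. Also, $q$ is bounded in terms of $\mu$. If $x=x_m$, then (\ref{shadow}) gives
\begin{equation}\label{bound}
A_{m+q+1}\le A_{m+1}+8|x||E_m|A_q\le2A_{m+1}.
\end{equation}

Fix a small interval $I$ of the principal nest. Let $m_1$ be the first time with $x_m\in I$. Given $m_i$, put $q_i=q(x_{m_i})$ and $\mu_i=\mu(x_{m_i})$, and let $m_{i+1}$ be the first time $m>m_i+q_i$ with $x_m\in I$. Put
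$$L_i=\log|E_{m_i}|,\qquad d_i=\log(1/|x_{m_i}|),\qquad \alpha_i=\log A_{m_i+1}.$$
Then $\alpha_i\ge L_i+d_i\ge L_i+\mu_i$. By Lemma \ref{summable}, $L_{i+1}\ge L_i+\mu_i-C$ with $C$ independent of $I$. So we can choose $I$ so small that the $L_i$ increase and
\begin{equation}\label{few}
(C_1+\log4)\,k\le\beta L_k+C .
\end{equation}
By (\ref{bound}) and Ma\~n\'e's Theorem, there is $K$, depending on $I$, such that
\begin{equation}\label{free}
A_{m_{i+1}}\le2e^{\alpha_i}+e^{L_{i+1}+K},\qquad L_i+\mu_i\le L_{i+1}+K .
\end{equation}

Choose $C_2$ with $\log|E_n|\ge1-C_2$ for all $n$. Call $i$ \emph{long} if $\mu_i$ exceeds a large threshold. By (\ref{mu}), the threshold can be chosen so that long indices satisfy
\begin{equation}\label{long}
K\le\beta\mu_i,\qquad \log|E_{q_i+1}|+C_2\le2(1+3\beta)\mu_i .
\end{equation}
Let $S_k$ be the sum of the $\mu_i$ over long $i<k$. The other bound periods have bounded length. By Ma\~n\'e's Theorem, the time between the $i$-th bound period and $m_{i+1}$ is $O(L_{i+1}-L_i)$. Hence
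\begin{equation}\label{time}
m_k\le\sum_{i<k\text{ long}}q_i+C_3L_k+C .
\end{equation}

\emph{The long bound periods are paid for by descents.} For $i<k$, consider the intervals $U_i=(\alpha_i,\log A_{m_{i+1}}-\log4)$, some of which may be empty. They are disjoint. By (\ref{free}), $U_i\subset(L_i+\mu_i,L_{i+1}+K)$.

So their union lies in $(L_1,L_k+K)$ and misses the intervals $(L_i+K,L_i+\mu_i)$ with $i<k$ long. The latter intervals are disjoint and also lie in $(L_1,L_k+K)$. Therefore
$$\sum_{i<k}|U_i|\le L_k-(1-\beta)S_k+C .$$
The rest of the growth of $\log A_n$ consists of at most $\log4$ per index $i$ and of the jumps $\alpha_i-\log A_{m_i}$. The jumps are controlled by (\ref{jumps}). Using (\ref{few}), we get
$$\alpha_k\le\theta\alpha_k+(1+\beta)L_k-(1-\beta)S_k+C .$$
Since $\alpha_k\ge L_k+d_k$ and $2(1-\theta)\ge1$, it follows that
\begin{equation}\label{budget}
2(1-\beta)S_k+d_k\le2(\theta+\beta)L_k+C .
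\end{equation}
In particular $S_k\le L_k+C$.

\emph{Induction.} Let $a>0$ be small; none of the constants depends on it. We prove by induction on $n$ that
\begin{equation}\label{H}
\log|E_n|\ge an-C_2 .
\end{equation}
Fix a large $k_0$ and require $a\le1/m_{k_0}$. Then (\ref{H}) holds for $n\le m_{k_0}$.

Let $m_k<n\le m_{k+1}$ with $k\ge k_0$. For long $i<k$ we have $q_i+1<n$, so (\ref{H}) and (\ref{long}) give $aq_i\le2(1+3\beta)\mu_i$. By (\ref{time}) and (\ref{budget}),
\begin{align*}
\log|E_{m_k+1}|-a(m_k+1)&\ge L_k-d_k-2(1+3\beta)S_k-aC_3L_k-C\\
&\ge(1-2\theta-10\beta-aC_3)L_k-C\ \ge\ \tfrac14(1-2\theta)L_k-C ,
\end{align*}
provided $aC_3\le(1-2\theta)/4$.

From time $m_k+1$ to time $n$, the orbit first shadows the orbit of $c$ for $i\le q_k$ steps, where $i<n$. There the derivative is at least $|E_i|/2$, and (\ref{H}) applies. For the remaining time the orbit avoids $I$, and Ma\~n\'e's Theorem applies. If $a$ is smaller than the expansion exponent outside $I$, we get
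$$\log|E_n|\ge an+\tfrac14(1-2\theta)L_k-C .$$
This implies (\ref{H}) if $k_0$ was chosen large enough. \qed

\section{Consequences}

\subsection{Proof of Theorem \ref{windows}}
Let $W\in\WW$ have period greater than two, and let $c$ be the endpoint of $W$ farther from its center. Then $W=W_k$ for a central top level $k$ of $c$, with $\delta_k\asymp|W|$ and $G_k\lesssim1$. Fix $\theta<1/2$ and the penalty given by Lemma \ref{count}. By Proposition \ref{key}, for $r=\kappa\delta_k$ we have
$$P(c,r)\ge\theta\log(1/r)-C,$$
with $C$ independent of $W$. Moreover, $|h[c-r,c+r]|\asymp|hW|$.

An interval of length $\rho$ meets boundedly many of the $hW$ of length comparable to $\rho$. So by Lemma \ref{count}, there are $O(\rho^{-s'})$ windows with $|hW|\asymp\rho$, for any $s'>1-\theta/K^2$. Choose $\theta$ and $s'<s$, and sum over dyadic $\rho$. \qed

\subsection{Proof of Theorem \ref{half}}
A non-regular map either has only repelling cycles or has a parabolic one, and there are countably many parabolic parameters. By Theorem \ref{shallowCE}, every other point of $\EE\sm\II$ fails to be shallow with respect to some $\WW_j$. So (\ref{deep}) gives
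\begin{equation}\label{finite}
\HD(h(\EE\sm\II))\le1-1/(2K^2).
\end{equation}
For $h=\mathrm{id}$ this is the upper bound.

For the lower bound we construct a Cantor set. Let $I=[-1,1]$ and $\hat I=[-3/2,3/2]$, and fix a large $m$. The map $P_{-2}$ is smoothly conjugate to the tent map on $(-2,2)$. So for $c$ close to $-2$ there are $M\gtrsim2^m$ inverse branches $\phi_i$ of $P_c^m$ on $\hat I$ with $|\phi_i'|\asymp2^{-m}$, continuous in $c$. We can take their images to be disjoint, contained in $\{1/10<|x|<1\}$, and present on both sides of $0$. The implied constants do not depend on $m$.

Call a parameter interval $J$ \emph{admissible of order $n$} if there are inverse branches $\psi_c:\hat I\to\R$ of $P_c^n$, continuous in $c\in J$, such that $c\in\psi_c(I)$ and $x_n=P_c^n(c)$ runs from one endpoint of $I$ to the other as $c$ runs over $J$. Such intervals exist arbitrarily close to $-2$: take the branch that lingers near the positive fixed point, and apply the Intermediate Value Theorem. With $T_n=\sum_{i\le n}|E_i|^{-1}$ we have
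\begin{equation}\label{length}
|J|\ge2\big/\sup_J\bigl(T_n|E_n|\bigr).
\end{equation}
We use two operations on admissible intervals.

\emph{Branching.} For each $i$ choose a subinterval on which $x_n$ runs across $\phi_i(I)$. This gives $M$ disjoint admissible intervals of order $n+m$. The derivative $|E_n|$ is multiplied by a factor $\asymp2^m$, and $T_n$ increases by $O_m(1/|E_n|)$.

\emph{Resonance of length $N\ge2$.} Assume that $D=|E_n|$ is large in terms of $N$ and $m$. Let $g(x)=\psi_c^{-1}(x^2+c)$ and $z_i=g^i(0)$, so that $z_1=x_n$. By the Koebe Theorem, $|g(x)-z_1|\asymp Dx^2$ as long as $g(x)\in I$. Suppose that $g$ has a minimum at $0$; the other case is symmetric. Take a branch $\phi=\phi_i$ with positive image.

As $z_1$ moves from $0$ to $1$, the sequence $0<z_1<\dots<z_N$ stays increasing until $z_N$ leaves $I$. So on some subinterval $J'$ the point $z_N$ runs across $\phi(I)$. On $J'$ we have $z_{i+1}-z_1\asymp Dz_i^2$ and $z_N\asymp1$. With constants depending on $N$ and $m$, this gives
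$$z_i\asymp D^{-1+2^{i-N}},\qquad 1\le i\le N.$$
The interval $\phi(\hat I)$ lies to the right of $z_{N-1}$, so it can be pulled back $N-1$ times by the increasing branch of $g$. Thus $J'$ is admissible of order $n'=n+(N-1)(n+1)+m$, and
\begin{equation}\label{res}
|E_{n+1}|\asymp D^{2^{1-N}},\qquad D\le|E_{n'}|\lesssim D^2 .
\end{equation}
By the Koebe Theorem, each application of $g$ adds $O(T_n/|E_{n+1}|)$ to $T_n$. The last $m$ steps add $O(1/D)$.

Start with one admissible interval and branch all the intervals repeatedly. After $q_k$ branchings in total, apply a resonance of length $k+1$ to each interval. Let $\Lambda=C2^m$, with a large absolute constant $C$. If the $q_k$ grow fast enough, then $T_n$ stays bounded, and $|E_n|\le\Lambda^{q_k}/C_k$ just before the $k$-th resonance, for any prescribed constants $C_k$. By (\ref{res}) and (\ref{length}), all intervals obtained after $q$ branchings then have length $\gtrsim\Lambda^{-2q}$.

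Give each of them mass $M^{-q}$. An interval of length $\Lambda^{-2q}$ meets boundedly many of them. By the mass distribution principle, the limit set has dimension at least $\log M/(2\log\Lambda)$. This tends to $1/2$ as $m\to\infty$.

Let $c$ belong to the limit set. By (\ref{res}), $\liminf n^{-1}\log|E_n|\le0$, so $P_c$ is not Collet--Eckmann. On the other hand, $|E_n|\to\infty$ along the orders of the admissible intervals, so $P_c$ is not regular. At these moments, arbitrarily small intervals around the critical value are mapped onto $I$. This is impossible for an infinitely renormalizable map, whose critical value is interior to a periodic interval all of whose iterates are short. So $c\in\EE\sm\II$. \qed

\subsection{Proof of Theorems \ref{main} and \ref{qs}}
Let $J$ be a window of the $n$-fold renormalization, and let $\sigma^n$ be the $n$-fold renormalization followed by straightening. By \cite[Theorem 1.5]{L3}, the map $\sigma^n$ takes a subinterval $J'\subset J$ onto $[-2,0]$ quasi-symmetrically, with dilatation independent of $n$ and $J$. The windows of the next level in $J$ lie in $J'$, and they correspond to the maximal windows.

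Let $h$ be $K$-qs. Let $H$ be the map $h\circ(\sigma^n|J')^{-1}$, rescaled so that $|H[-2,0]|=1$. It extends to a $K'$-qs map, where $K'$ depends only on $K$. By Theorem \ref{windows}, and because the interval $(-3/4,0)$ contains no windows,
$$\sum_{W\in\WW}|HW|^{s_0}\le C,\qquad \sum_{W\in\WW}|HW|\le1-\kappa,$$
where $s_0<1$, $C$ and $\kappa$ depend only on $K$. By H\"older's inequality, $\sum|HW|^s\le1$ for some $s=s(K)<1$.

Hence the sum of $|hJ|^s$ over the windows $J$ of level $n$ does not increase with $n$, while the lengths $|hJ|$ tend to zero. These intervals cover $h\II$, so $\HD(h\II)\le s$. Together with (\ref{finite}), this proves Theorem \ref{qs}.

Finally, $\II\subset\EE$, and $\HD(\II)\ge1/2$ by \cite{L4}. So Theorem \ref{half} gives $\HD(\EE)=\HD(\II)<1$. \qed

\section{Appendix: Two applications of the Schwarz Lemma}

\begin{lem}\label{A1}
Let $F$ be holomorphic on a topological disk $\Delta$. Suppose that it takes each of the values $0$ and $1$ exactly once, counted with multiplicity, at $z_0$ and $z_1$ respectively. Let $z_0,z_1,z$ lie in a set of hyperbolic diameter at most $R$. There are $\kappa$ and $C$, depending only on $R$, such that if $|F(z)|<\kappa$ then
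$$|z-z_0|\le C|F(z)|\,|z_1-z_0| .$$
\end{lem}

\begin{proof}
By the Koebe Theorem we may assume that $\Delta=\D$, $z_0=0$ and $|z|,|z_1|\le r<1$. Fix $r'\in(r,1)$ and put $\rho_1=|z_1|r'/r$.

For $\rho_1\le\rho\le r'$, the circle of radius $\rho$ has bounded hyperbolic length in the annulus $\{|z_1|<|w|<1\}$. The function $F$ maps this annulus into $\C\sm\{0,1\}$. So the image of the circle has bounded hyperbolic length there. It winds around $1$, so it cannot come close to $0$. Thus $|F|\ge\kappa$ on all these circles.

It follows that $|z|<\rho_1$. The minimum principle for the non-vanishing function $F(w)/w$ now gives $|F(z)/z|\ge\kappa/\rho_1$.
\end{proof}

\begin{lem}\label{A2}
Let $V$ be a tube over $\Delta\ni c$, and let $\xi$ and $w$ be holomorphic functions on $\Delta$ with values in $V$. Put $\sigma=\dist(c,\partial\Delta)$ and $b=\dist(\xi(c),\partial V(c))$. If $\xi(c')=w(c')$, then
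$$|c'-c|\gtrsim\sigma\min\bigl(1,\ |\xi(c)-w(c)|/b\bigr).$$
\end{lem}

\begin{proof}
Choose $z_0,z_1\in\partial V(c)$ with $|z_0-\xi(c)|=|z_1-z_0|=b$, and follow them under the motion. In the coordinate $(z-z_0)/(z_1-z_0)$, both $\xi$ and $w$ omit the values $0$ and $1$. At $c$, the value of $\xi$ is a definite distance from $0$, $1$ and $\infty$.

Suppose $|c'-c|/\sigma$ is small. By the Schwarz Lemma, $\xi$ changes by $O(|c'-c|/\sigma)$ in this coordinate between $c$ and $c'$. The same holds for $w$, by the Schwarz Lemma applied from $c'$, where $w=\xi$. Hence $|\xi(c)-w(c)|/b\lesssim|c'-c|/\sigma$.
\end{proof}

\end{document}
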